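\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remarks}{\bf Remarks}
\newtheorem*{remark}{\bf Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\gS}{\mathfrak S}
\newcommand{\gm}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}

\title[Total bandwidth of periodic elliptic operators]{Optimal lower bounds
for the total bandwidth and the absolutely continuous spectrum of periodic
elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Schr\"odinger operators on $\Z^d$-periodic Riemannian manifolds of
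dimension $n$. They include all real self-adjoint second order elliptic
operators on $\R^n$ with smooth periodic coefficients. We prove that the total
length of the bands below a large energy $\la$ is at least $c\la$, and that the
absolutely continuous part of the integrated density of states is at least
$c\sqrt\la$. No condition on the geodesic flow is imposed. Both exponents are
optimal for every $n\ge3$. It follows that for $n\le3$ the absolutely continuous
spectrum always has infinite Lebesgue measure. We also find the best constant in
the upper limit version of the second estimate, and this version holds for
bounded measurable coefficients. The proof uses trace formulas for functions of
the operator that have both a positive kernel and a finite range. Their traces
are sums over closed polygons in the quotient manifold.
\end{abstract}

\maketitle

\section{Introduction}

Periodic elliptic operators describe waves in crystals and in composite media,
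see the survey \cite{Ku16}. Their spectrum is a union of bands $\sigma_j$,
$j\ge1$. A wave can travel through the medium only at energies lying in bands of
positive length. Our goal is to estimate from below how much of this spectrum
there must be at high energies, whatever the coefficients are.

In dimension one the answer is classical. All bands have positive length, and
for smooth coefficients they fill almost all of a long interval. Two-sided
estimates of the gaps are given in \cite{K98}. For the discrete operator on $\Z$
the total bandwidth was estimated by Last \cite{L92}.

For the operator $-\Delta+V$ on $\R^n$ with the Euclidean Laplacian and a smooth
potential, the spectrum is absolutely continuous \cite{T73}. For $n\ge2$ it also
contains a half-line \cite{DT82,P08}. The proofs treat $V$ as a perturbation of
an operator with constant coefficients.

Much less is known when the leading coefficients vary. On periodic manifolds a
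band may shrink to a point \cite{KOS89}, and in Example \ref{Ex} almost all bands
do so. On periodic graphs, two-sided estimates of the total bandwidth were proved
by Korotyaev and Saburova \cite{KS22}. They point out that such estimates are not
known for continuous operators in higher dimensions.

In this paper we solve the problem of the lower estimate for continuous
operators. We determine the smallest possible order of growth of the total
bandwidth and of the number of absolutely continuous states, over all periodic
metrics and potentials in any dimension $n\ge3$.

\subsection{Schr\"odinger operators on periodic manifolds}
Let $X$ be a smooth connected Riemannian manifold of dimension $n\ge1$ without
boundary, with distance $\rho$. The group $\Z^d$, $d\ge1$, acts on $X$ freely and
properly by isometries, written $x\mapsto x+m$. We assume that the quotient
$X_*=X/\Z^d$ is compact, and we fix a bounded measurable fundamental domain
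$\Omega\subset X$. We study the self-adjoint operator
\begin{equation}\label{H}
H=-\Delta+V\quad\text{on }L^2(X),\qquad V\in C^\infty(X,\R),\quad V(x+m)=V(x),
\end{equation}
where $\Delta$ is the Laplace--Beltrami operator. The letters $c,C$ denote
positive constants that may change from line to line.

\begin{remark}
Let $w>0$, the real matrix $A=A^T>0$ and the real function $V$ be smooth and
periodic on $\R^n$. Then $-w^{-1}\operatorname{div}A\nabla+V$ on
$L^2(\R^n,w\,dx)$ is unitarily equivalent to an operator \eqref{H}. Indeed, take
the metric $wA^{-1}$ and write $w\,dx=h^2d\mathrm{vol}$. Multiplication by $h$
transforms the operator into $-\Delta+V+h^{-1}\Delta h$.
\end{remark}

\subsection{Indices of closed geodesics}
A closed curve in $X_*$ lifts to a curve joining a point $x$ to a point $x+m$. We
call $m$ its \emph{index}. For a non-zero $k\in\T^d=\R^d/(2\pi\Z)^d$ put
\begin{equation}\label{Lk}
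I_k=\{m\in\Z^d:\langle m,k\rangle\notin2\pi\Z\},\qquad
L(k)=\inf_{x\in X,\ m\in I_k}\rho(x,x+m).
\end{equation}
The infimum is positive and is attained. Suppose that $\rho(x,x+m)=L(k)$ with
$m\in I_k$. Extend a shortest segment from $x$ to $x+m$ to a unit speed curve
$\gamma$ with $\gamma(s+L(k))=\gamma(s)+m$. Every arc of $\gamma$ of length
$L(k)$ is minimizing, so $\gamma$ is a geodesic. Thus $L(k)$ is the length of the
shortest closed geodesics in $X_*$ with index in $I_k$.

Let $Z_k\subset X_*$ be the union of these shortest geodesics, and let
$v_k(\delta)$ be the volume of the $\delta$-neighbourhood of $Z_k$. For
$0<\delta\le1$ and $a\ge1$ we have
\begin{equation}\label{vk}
v_k(\delta)\ge c\,\delta^{n-1},\qquad v_k(a\delta)\le C_a\,v_k(\delta).
\end{equation}
The first bound holds because $Z_k$ contains a geodesic arc. For the second one,
take a maximal $\delta$-separated subset of $Z_k$, with $P$ points, and note that
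$cP\delta^n\le v_k(\delta)\le v_k(a\delta)\le C_aP\delta^n$.

\subsection{Spectrum of Schr\"odinger operators}
We recall the Floquet theory, see \cite{KOS89,Ku16}. The operator $H$ is the
direct integral over $k\in\T^d$ of the fiber operators $H(k)$. The operator
$H(k)$ is given by the expression \eqref{H} on functions satisfying
$u(x+m)=e^{i\langle m,k\rangle}u(x)$, with the norm of $L^2(\Omega)$. It has
eigenvalues $\la_1(k)\le\la_2(k)\le\dots$, and
$$
\sigma(H)=\bigcup_{j\ge1}\sigma_j,\qquad
\sigma_j=\la_j(\T^d)=[\la_j^-,\la_j^+].
$$
Put $N(\la,k)=\#\{j:\la_j(k)\le\la\}$. The number of overlapping bands at the
energy $\la$ is
$$
\gm(\la)=\#\{j:\la_j^-\le\la<\la_j^+\}=\max_kN(\la,k)-\min_kN(\la,k).
$$
The \emph{total bandwidth} below $\la$ is
\begin{equation}\label{S}
\gS(\la)=\sum_{j\ge1}\big|\sigma_j\cap(-\infty,\la]\big|
=\int_{-\infty}^\la\gm(E)\,dE .
\end{equation}

Let $\nu(E)=\min_k\dim\ker(H(k)-E)$. By analyticity in $k$, this minimum is
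attained for almost all $k$. The numbers $E$ with $\nu(E)>0$ are called
\emph{flat bands}. They form a discrete set and are exactly the eigenvalues of
$H$. The singular continuous spectrum of $H$ is empty \cite{FS06}. Hence the
absolutely continuous part of the integrated density of states is
\begin{equation}\label{Nac}
N_{ac}(\la)=\int_{\T^d}\widetilde N(\la,k)\frac{dk}{(2\pi)^d},\qquad
\widetilde N(\la,k)=N(\la,k)-\sum_{E\le\la}\nu(E).
\end{equation}
Here $\widetilde N(\cdot,k)$ counts the eigenvalues of $H(k)$ that remain after
each flat band $E$ has been removed $\nu(E)$ times. We call them the
\emph{reduced eigenvalues}.

\medskip

Section \ref{S2} contains the main results:

$\bullet$ estimates of the total bandwidth and of the measure of the spectrum
(Theorem \ref{T1} and Corollary \ref{C1});

$\bullet$ estimates of the absolutely continuous spectrum (Theorems \ref{T2} and
\ref{T3}).

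\noindent The trace formulas are derived in Section \ref{S3}. We estimate the
total bandwidth in Section \ref{S4} and the absolutely continuous spectrum in
Section \ref{S5}. In Section \ref{S6} we compute the example that shows
optimality.

\section{Main results}\label{S2}

\subsection{Overview of known results}
Absolute continuity for all smooth periodic elliptic operators of second order on
$\R^n$ is formulated as a conjecture in \cite[Conjecture 6.13]{Ku16}. It has been
proved for $n=2$ \cite{M98} and under a reflection symmetry \cite{Fr02}. Flat
bands are also absent for generic coefficient tensors \cite{G26}. They can occur
for non-smooth coefficients \cite{F01} and on periodic manifolds \cite{KOS89}.

The results we know for \emph{arbitrary} coefficients concern the bottom of the
spectrum. The first band has positive length \cite{KOS89}. For divergence form
operators on $\R^n$ with bounded measurable coefficients there are no eigenvalues
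near the bottom \cite{AKS23,DG23}. We have not found any estimate from below of
$\gS(\la)$ or $N_{ac}(\la)$ that grows with $\la$ and is valid in this generality.

\subsection{Estimates of the total bandwidth}

\begin{theorem}\label{T1}
Let $H$ be the operator \eqref{H} and let $k\in\T^d$, $k\ne0$. Then there are
$c,C,\la_0>0$ such that for all $\la\ge\la_0$
\begin{equation}\label{E1}
c\,\la^{\frac{n+3}4}\,v_k(\la^{-\frac14})\le
\int_{-\infty}^\la|N(E,0)-N(E,k)|\,dE\le\gS(\la)\le C\la^{\frac{n+1}2}.
\end{equation}
In particular, for every periodic metric and every periodic potential,
\begin{equation}\label{E2}
\gS(\la)\ge c\,\la\qquad\text{for all large }\la .
\end{equation}
\end{theorem}

\begin{remarks}
1) The upper estimate is a routine consequence of the Weyl law, and we do not
claim that it is optimal.

2) If the shortest closed geodesics are non-degenerate, then a linear lower
bound can also be derived from the trace formula of Duistermaat and Guillemin
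\cite{DG75}. For a general smooth metric these geodesics may be degenerate to
infinite order and may form a fractal set. Then no stationary phase expansion is
available, and we use positivity instead. Lower bounds for the spectral function
based on shortest geodesics can be found in \cite{JP07}.

3) The proof of the lower estimate has four steps.

\noindent$\bullet$ In Lemma \ref{Lball} we show that a certain Bessel function
$B_\tau$ of $\tau\sqrt H$ has a kernel comparable to the normalized indicator of
a ball of radius $\tau$.

\noindent$\bullet$ In Theorem \ref{Ttr} we write
$g(\tau)=\Tr B_\tau^p(0)-\Tr B_\tau^p(k)$ as a sum of non-negative integrals over
closed polygons with $p$ sides. For powers of the operator on a graph, the same
comparison of two traces, with cycles in place of polygons, is due to Korotyaev
and Saburova \cite{KS22}.

\noindent$\bullet$ The function $g$ vanishes for $\tau<L(k)/p$. In Lemma
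\ref{Lpol} we show that it grows at least like a fixed power to the right of this
point.

\noindent$\bullet$ In Lemmas \ref{Lpsi} and \ref{Lup} we convert this loss of
smoothness into a lower bound for $|N(E,0)-N(E,k)|$. Since $g\ge0$, we can do so
for every large $\la$, and not only along a sequence.
\end{remarks}

\begin{corollary}\label{C1}
Let $n\ge2$ and $k\ne0$. Then for all large $\la$
\begin{equation}\label{E3}
\big|\sigma_{ac}(H)\cap(-\infty,\la]\big|\ge
c\int_{\la_0}^\la E^{\frac{1-n}4}v_k(E^{-\frac14})\,dE .
\end{equation}
The right-hand side is at least $c\sqrt\la$ for $n=2$ and at least $c\log\la$ for
$n=3$. Thus, for $n\le3$, the absolutely continuous spectrum of every operator
\eqref{H} has infinite Lebesgue measure.
\end{corollary}

\begin{remark}
For $n\ge4$ we obtain infinite measure only when the integral in \eqref{E3}
diverges. We do not know whether the measure is infinite in all cases. Our
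results do not exclude flat bands, and they do not imply that the number of gaps
is finite.
\end{remark}

\subsection{Estimates of the absolutely continuous spectrum}

\begin{theorem}\label{T2}
Let $H$ be the operator \eqref{H} and let $k\ne0$.

i) For all large $\la$
\begin{equation}\label{E4}
N_{ac}(\la)\ge c\,\la^{\frac{n+1}4}v_k(\la^{-\frac14})\ge c'\sqrt\la .
\end{equation}

ii) The gaps $(E_j^-,E_j^+)\subset[1,\infty)$ of $\sigma_{ac}(H)$ satisfy
\begin{equation}\label{E5}
\sum_j\Big(\frac{E_j^+-E_j^-}{E_j^-}\Big)^2<\infty .
\end{equation}
In particular, for each $\ve>0$ the set $\sigma_{ac}(H)$ meets
$[\la,(1+\ve)\la]$ for all large $\la$.
\end{theorem}

The next theorem gives the best constant and needs no smoothness. Consider
\begin{equation}\label{Hr}
H=-\operatorname{div}A\nabla+V\quad\text{on }L^2(\R^n),
\end{equation}
defined by its quadratic form. Here $A$ and $V$ are real, bounded, measurable and
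$\Z^n$-periodic, and $A=A^T\ge cI$. In this case $d=n$, and in \eqref{Lk} we use
the distance
$$
\rho(x,y)=\sup\{w(x)-w(y):\ w\in C^\infty(\R^n,\R)\text{ bounded},\
\langle A\nabla w,\nabla w\rangle\le1\text{ a.e.}\}.
$$
It is comparable to $|x-y|$, so $L(k)>0$. The facts recalled in Subsection 1.3
remain true for \eqref{Hr}.

\begin{theorem}\label{T3}
Let $H$ be the operator \eqref{H} or the operator \eqref{Hr}. Then
\begin{equation}\label{E6}
\limsup_{\la\to\infty}\frac{N_{ac}(\la)}{\sqrt\la}\ge\frac1\pi\sup_{k\ne0}L(k).
\end{equation}
In particular, the absolutely continuous spectrum of $H$ is unbounded.
\end{theorem}

\subsection{Examples}

\begin{example}\label{Ex}
For each $n\ge3$ there is a $\Z$-periodic manifold of dimension $n$ on which
$L(k)=1$ for all $k\ne0$ and the operator $H=-\Delta$ satisfies
\begin{equation}\label{E7}
\gS(\la)=\la,\qquad N_{ac}(\la)=\frac{\sqrt\la}\pi\qquad\text{for all }\la\ge0 .
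\end{equation}
\end{example}

\begin{remarks}
1) Thus the bound \eqref{E2} and the bound $N_{ac}(\la)\ge c'\sqrt\la$ cannot be
improved, and \eqref{E6} can be an identity. Here optimality refers to the class
of all periodic manifolds. We do not claim it for the subclass $X=\R^n$, $d=n$.

2) The manifolds in this example cover torus bundles over a circle. For $n=3$
they include covers of Sol-manifolds, and the separation of variables that we use
is known, see \cite{BDV06}.
\end{remarks}

\section{Trace formulas}\label{S3}

In Sections \ref{S3}--\ref{S5} we assume that $H\ge1$. This is achieved by adding
a constant to $V$, which by \eqref{vk} does not affect our statements. We fix
$k\ne0$ and write
$$
L=L(k),\qquad v=v_k,\qquad \beta=\tfrac{n+1}2 .
$$

\subsection{Averages over balls}
Let $b_\alpha(s)=\Gamma(\alpha+1)(2/s)^\alpha J_\alpha(s)$ be the normalized
Bessel function, and let $b=b_{n/2}$. We use four standard facts. First,
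\begin{equation}\label{b1}
b(s)=c_n\int_{-1}^1(1-t^2)^{\frac{n-1}2}\cos(st)\,dt .
\end{equation}
Second,
\begin{equation}\label{b2}
-\partial_\la\,b_\alpha(\tau\sqrt\la)=\frac{\tau^2}{4(\alpha+1)}\,
b_{\alpha+1}(\tau\sqrt\la).
\end{equation}
Third, for $l=0,1,\dots$ the function $b_{n/2+l}(\tau|\xi|)$, $\xi\in\R^n$, is the
Fourier transform of the probability density proportional to
$(1-|z|^2/\tau^2)^l$ on the ball $|z|<\tau$. Fourth, on each half-line
$s\ge s_0>0$,
\begin{equation}\label{b3}
b(s)=e^{is}a_+(s)+e^{-is}a_-(s),\qquad |a_\pm^{(l)}(s)|\le C_ls^{-\beta-l},
\quad l\ge0.
\end{equation}

\begin{lemma}\label{Lball}
There is $\tau_1>0$, smaller than the injectivity radius of $X_*$, with the
following property. For $0<\tau\le\tau_1$ the operator $B_\tau=b(\tau\sqrt H)$ has
a real kernel $B_\tau(x,y)$ that vanishes for $\rho(x,y)>\tau$ and satisfies
\begin{equation}\label{ball}
c\,\tau^{-n}\le B_\tau(x,y)\le C\tau^{-n}\qquad\text{for }\rho(x,y)<\tau .
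\end{equation}
\end{lemma}

\begin{proof}
We use the Hadamard parametrix, see \cite[Sections 17.4, 17.5]{H85}. It states
that there are $t_1>0$ and $l_0$ such that for $|t|\le t_1$
\begin{equation}\label{Had}
\cos(t\sqrt H)(x,y)=\sum_{l=0}^{l_0}u_l(x,y)\,W_l(t,\rho(x,y))+\mathcal R(t,x,y).
\end{equation}
Here the functions $u_l$ are smooth near the diagonal and $u_0(x,x)=1$. The
remainder $\mathcal R$ is continuous and bounded, and $W_l$ is the Euclidean
distribution
$$
W_l(t,|z|)=\frac1{(2\pi)^n}\int_{\R^n}e^{i\langle z,\xi\rangle}
\big[(-\partial_\la)^l\cos(t\sqrt\la)\big]_{\la=|\xi|^2}\,d\xi .
$$
All terms in \eqref{Had} vanish for $\rho(x,y)>|t|$. The bounds are uniform on
$X$ by periodicity.

Put $t=\tau t'$ in \eqref{Had} and integrate over $|t'|\le1$ with the weight from
\eqref{b1}. The left-hand side becomes $B_\tau(x,y)$, and $\mathcal R$ contributes
$O(1)$. The distribution $W_l$ becomes the inverse Fourier transform of
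$(-\partial_\la)^lb(\tau\sqrt\la)$ at $\la=|\xi|^2$. By \eqref{b2} and the third
fact, this is
$$
\kappa_l\,\tau^{2l-n}(1-|z|^2/\tau^2)^l\quad\text{for }|z|<\tau,
$$
and zero for $|z|>\tau$, with constants $\kappa_l>0$. Since
$u_0(x,y)=1+O(\tau)$ for $\rho(x,y)<\tau$, we obtain
$B_\tau(x,y)=\tau^{-n}(\kappa_0+O(\tau))$ there. This gives \eqref{ball} for small
$\tau$. The kernel is real because $H$ has real coefficients.
\end{proof}

\subsection{Trace formulas for fiber operators}
Fix an \emph{odd} integer $p\ge3$ such that
$$
\tau_0=L/p\le\tau_1/2 .
$$
For $m\in\Z^d$ and $0<\tau\le\tau_1$ define
\begin{equation}\label{Tm}
T_m(\tau)=\int_{\Omega\times X^{p-1}}B_\tau(x_0,x_1)B_\tau(x_1,x_2)\cdots
B_\tau(x_{p-1},x_0+m)\,dx_0\cdots dx_{p-1}.
\end{equation}
By Lemma \ref{Lball}, this is the integral of a positive weight over the closed
polygons in $X_*$ that have index $m$ and $p$ sides shorter than $\tau$. Only
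finitely many $T_m(\tau)$ are non-zero. We also put
\begin{equation}\label{f}
\varphi=b^p,\qquad f(r)=N(r^2,0)-N(r^2,k),\quad r\ge0 .
\end{equation}
Note that $f(r)=0$ for $r<1$, and $|f(r)|\le Cr^n$ by the Weyl law.

\begin{theorem}\label{Ttr}
For $0<\tau\le\tau_1$ the function
$g(\tau)=\Tr\varphi(\tau\sqrt{H(0)})-\Tr\varphi(\tau\sqrt{H(k)})$ satisfies
\begin{equation}\label{tr}
g(\tau)=\sum_{m\in I_k}\big(1-\cos\langle m,k\rangle\big)T_m(\tau)
=-\tau\int_1^\infty f(r)\,\varphi'(\tau r)\,dr .
\end{equation}
In particular, $g\ge0$ on $(0,\tau_1]$, and $g(\tau)=0$ for $\tau<\tau_0$.
\end{theorem}

\begin{proof}
The fiber $B_\tau(k)=b(\tau\sqrt{H(k)})$ has the kernel
$$
\sum_me^{i\langle m,k\rangle}B_\tau(x,y+m),\qquad x,y\in\Omega .
$$
This kernel is bounded, so $B_\tau(k)$ is a Hilbert--Schmidt operator. The trace
of $B_\tau^p(k)$ is therefore the integral over $\Omega^p$ of the cyclic product
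of $p$ such kernels. By periodicity we may unfold $p-1$ of the integrations to
$X$, and we get
$$
\Tr B_\tau^p(k)=\sum_me^{i\langle m,k\rangle}T_m(\tau)
=\sum_m\cos\langle m,k\rangle\,T_m(\tau).
$$
The second equality holds because the trace and all $T_m$ are real. Subtracting
this from the same formula at the quasimomentum $0$ gives the first identity in
\eqref{tr}.

Next, $g(\tau)=\int\varphi(\tau r)\,df(r)$. By \eqref{b3}, both $\varphi(s)$ and
$\varphi'(s)$ are $O(s^{-p\beta})$, and $p\beta>n+1$. So we may integrate by parts,
which gives the second identity.

Finally, $T_m\ge0$ by Lemma \ref{Lball}. If $m\in I_k$ and $T_m(\tau)\ne0$, then
$L\le\rho(x_0,x_0+m)\le p\tau$ for some $x_0$.
\end{proof}

\subsection{Polygons near the shortest geodesics}

\begin{lemma}\label{Lpol}
For all sufficiently small $\ve>0$
\begin{equation}\label{pol}
g(\tau_0+\ve)\ge c\,\ve^{(p-1)\beta}\,v(\sqrt\ve).
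\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma$ be any unit speed geodesic in $X$, and let $\xi\perp\gamma'(s)$ and
$\xi'\perp\gamma'(s')$ be small tangent vectors. Suppose that $s'-s$ is close to
$\tau_0$, so that it is positive and less than the injectivity radius. Then
\begin{equation}\label{var}
\rho\big(\exp_{\gamma(s)}\xi,\ \exp_{\gamma(s')}\xi'\big)
\le s'-s+C_1\big(|\xi|^2+|\xi'|^2\big).
\end{equation}
Indeed, the left-hand side is smooth in $(\xi,\xi')$ and equals $s'-s$ at the
origin. Its differential there vanishes by the first variation formula. The
constant $C_1$ does not depend on $\gamma$, since $X_*$ is compact.

Put $\delta=\eta\sqrt\ve$, where $0<\eta\le1$ and $2C_1\eta^2<\frac12$. Let
$x_0\in\Omega$ project into the $\delta$-neighbourhood of $Z_k$. Then $x_0$ is
within distance $\delta$ of a unit speed geodesic $\gamma$ with
$\gamma(s+L)=\gamma(s)+m$ for some $m\in I_k$. Taking the nearest point on a short
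arc of $\gamma$ as $\gamma(0)$, we have
$$
x_0=\exp_{\gamma(0)}\xi_0,\qquad \xi_0\perp\gamma'(0),\quad|\xi_0|\le\delta .
$$
The point $x_p=x_0+m$ has the same form with $\gamma(L)$ in place of $\gamma(0)$.
For $i=1,\dots,p-1$ consider the set
$$
Q_i=\{\exp_{\gamma(s)}\xi:\ |s-i\tau_0|\le\ve/4,\ \xi\perp\gamma'(s),\
|\xi|\le\delta\}.
$$
Its volume is at least $c\,\ve\delta^{n-1}=c'\ve^\beta$. If $x_i\in Q_i$ for all
these $i$, then \eqref{var} gives
$$
\rho(x_i,x_{i+1})\le\tau_0+\ve/2+2C_1\delta^2<\tau_0+\ve,\qquad i=0,\dots,p-1 .
$$
By \eqref{ball}, the integrand in \eqref{Tm} with $\tau=\tau_0+\ve$ is then at
least $c$.

Only finitely many indices $m$ can occur here, so
$1-\cos\langle m,k\rangle\ge c$ for all of them. Thus, for each such $x_0$, the
sum over $m$ and the integral over $x_1,\dots,x_{p-1}$ in \eqref{tr} contribute at
least $c\,\ve^{(p-1)\beta}$. All other contributions are non-negative. Integrating
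in $x_0$ we obtain $g(\tau_0+\ve)\ge c\,\ve^{(p-1)\beta}v(\eta\sqrt\ve)$, and
\eqref{pol} follows from \eqref{vk}.
\end{proof}

\section{Estimates of the total bandwidth}\label{S4}

\subsection{Dependence on the quasimomentum}
For $r\ge0$ put $\cN(r,k')=N(r^2,k')$ and
$\widetilde\cN(r,k')=\widetilde N(r^2,k')$. Both functions are taken to be zero for
$r<0$.

\begin{lemma}\label{Llip}
Let $H\ge1$ be the operator \eqref{H} or \eqref{Hr}. There is $C_0>0$ such that for
all $r\in\R$ and $k',k''\in\T^d$
\begin{equation}\label{lip}
\cN(r,k')\le\cN(r+C_0,k''),\qquad
\widetilde\cN(r,k')\le\widetilde\cN(r+C_0,k'').
\end{equation}
In particular,
\begin{equation}\label{lip2}
\widetilde\cN(r,k')\le N_{ac}\big((r+C_0)^2\big),\qquad r\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity there is a smooth map $w:X\to\R^d$ with
$w(x+m)=w(x)+m$. Take $k',k''\in[-\pi,\pi]^d$ and let
$k(t)=(1-t)k'+tk''$. Multiplication by $e^{-i\langle k(t),w\rangle}$ transforms
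$H(k(t))$ into the operator on $L^2(X_*)$ with the form
$$
\|du+i\langle k(t),dw\rangle u\|^2+\int V|u|^2,\qquad u\in H^1(X_*).
$$
In the case \eqref{Hr} the first norm is the one defined by $A$. This is a
self-adjoint analytic family with compact resolvent. By Rellich's theorem
\cite[Chapter VII]{Ka76}, its eigenvalues can be listed as analytic functions
$\mu_l(t)$, $0\le t\le1$. If $u$ is the corresponding normalized eigenfunction,
then
$$
|\mu_l'(t)|\le C\|du+i\langle k(t),dw\rangle u\|
\le C\sqrt{\mu_l+\|V\|_\infty}\le C'\sqrt{\mu_l}.
$$
Hence $|\sqrt{\mu_l(1)}-\sqrt{\mu_l(0)}|\le C_0$, which proves the first inequality
in \eqref{lip}.

Let $E$ be a flat band. For every $t$, at least $\nu(E)$ of the numbers $\mu_l(t)$
equal $E$. A non-constant $\mu_l$ takes the value $E$ only finitely many times, and
there are countably many $l$. So at least $\nu(E)$ of the functions $\mu_l$ are
identically $E$. Remove $\nu(E)$ of them for each $E$. The remaining functions list
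the reduced eigenvalues, and the second inequality in \eqref{lip} follows.
Averaging it over $k''$ gives \eqref{lip2}.
\end{proof}

\subsection{Test functions}
We fix an integer $q\ge p\beta+2$.

\begin{lemma}\label{Lpsi}
There is a real Schwartz function $\psi$ on $\R$ with
\begin{equation}\label{psi}
\operatorname{supp}\widehat\psi\subset[-1,1],\qquad
|\widehat\psi(\omega)|\le C|\omega|^q,
\end{equation}
which has the following property. Let $G\ge0$ be integrable and vanish on
$(-\infty,0)$, and let $U(s)=\int_0^sG$. If $\ve>0$ and
\begin{equation}\label{doub}
U(t\ve)\le t^qU(\ve)\qquad\text{for all }t\ge1,
\end{equation}
then
\begin{equation}\label{low}
\int G(s)\,\psi(s/\ve)\,ds\ge\tfrac12\,U(\ve).
\end{equation}
\end{lemma}

\begin{proof}
Take a Schwartz function $K\ge0$ with $K\ge1$ on $[0,1]$ and
$\operatorname{supp}\widehat K\subset[-1,1]$. For example, $K$ may be a multiple of
$h^2$, where $\widehat h$ is a non-zero, even, non-negative bump function supported
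in $[-\frac12,\frac12]$. For $a\ge1$ put
$$
\psi(s)=\sum_{l=0}^q(-1)^l\binom ql K(s+la).
$$
Then $\widehat\psi(\omega)=(1-e^{ia\omega})^q\widehat K(\omega)$, so \eqref{psi}
holds. Since $K$ decays rapidly,
$$
|\psi(s)-K(s)|\le C_2\,a^{-1}(1+s)^{-q-1},\qquad s\ge0,
$$
where $C_2$ does not depend on $a$. By \eqref{doub} and monotonicity we have
$U(t\ve)\le(1+t)^qU(\ve)$ for all $t\ge0$. Integration by parts gives
$$
\int_0^\infty\frac{G(s)\,ds}{(1+s/\ve)^{q+1}}
=(q+1)\int_0^\infty\frac{U(t\ve)\,dt}{(1+t)^{q+2}}\le(q+1)U(\ve).
$$
Also $\int G(s)K(s/\ve)\,ds\ge U(\ve)$. Thus \eqref{low} holds when
$a\ge2(q+1)C_2$.
\end{proof}

Choose $\chi\in C_0^\infty((\tau_0/2,2\tau_0))$ with $0\le\chi\le1$ and $\chi=1$
near $\tau_0$. From now on
\begin{equation}\label{G}
G(s)=\chi(\tau_0+s)\,g(\tau_0+s),\qquad U(s)=\int_0^sG .
\end{equation}
By Theorem \ref{Ttr}, the function $G$ is bounded, non-negative and compactly
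supported, and it vanishes for $s<0$.

\begin{lemma}\label{Lup}
For $0<\ve\le1$
\begin{equation}\label{up}
\Big|\int G(s)\,\psi(s/\ve)\,ds\Big|\le
C\ve^{q+1}\Big(1+\int_1^{2/\ve}|f(r)|\,r^{q-p\beta}\,dr\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{tr} and Fubini's theorem, the integral on the left equals
$-\int_1^\infty f(r)\Phi(r)\,dr$, where
$$
\Phi(r)=\int w_r(\tau)\,\psi\Big(\frac{\tau-\tau_0}\ve\Big)d\tau,\qquad
w_r(\tau)=\chi(\tau)\,\tau\,\varphi'(\tau r).
$$
Since $p$ is odd, \eqref{b3} gives
$$
\varphi'(s)=\sum_{l\text{ odd},\ |l|\le p}e^{ils}a_l(s),\qquad
|a_l^{(i)}(s)|\le C_is^{-p\beta-i},\quad s\ge\tau_0/2 .
$$
It is important that there is no term with $l=0$. For $r\ge1$ each derivative of
$\chi(\tau)\tau a_l(\tau r)$ with respect to $\tau$ is $O(r^{-p\beta})$. Hence, for
every $Q$,
$$
|\widehat w_r(\omega)|\le C_Q\,r^{-p\beta}\sum_l(1+|\omega-lr|)^{-Q}.
$$
Parseval's identity and \eqref{psi} now give
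\begin{equation}\label{Phi}
|\Phi(r)|\le C_Q\,\ve^{q+1}r^{-p\beta}\sum_l\int_{|\omega|\le1/\ve}
\frac{|\omega|^q\,d\omega}{(1+|\omega-lr|)^Q}.
\end{equation}
Take $Q=q+n+3$. Since $|\omega|\le Cr(1+|\omega-lr|)$, we have
$|\Phi(r)|\le C\ve^{q+1}r^{q-p\beta}$ for all $r\ge1$.

If $r\ge2/\ve$, then in \eqref{Phi} we have $|\omega|\le r/2$ and
$|\omega-lr|\ge r/2$, because $l\ne0$. So
$|\Phi(r)|\le C\ve^{q+1}r^{-n-2}$ for such $r$. Since $|f(r)|\le Cr^n$, these two
bounds give \eqref{up}.
\end{proof}

\subsection{Proofs of the estimates}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $R$ be large. We integrate \eqref{pol} over $\ve\in[1/(2R),1/R]$ and use
\eqref{vk}. This gives
\begin{equation}\label{U}
U(1/R)\ge c\,R^{-(p-1)\beta-1}\,v(R^{-1/2})\ge c'R^{-p\beta}.
\end{equation}
The function $s^{-q}U(s)$ is continuous for $s>0$ and tends to $0$ at infinity. Let
$\ve$ be a point where it attains its maximum over $[1/R,\infty)$. Then
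\eqref{doub} holds, and
\begin{equation}\label{W}
\ve^{-q}U(\ve)\ge R^qU(1/R)\ge c'R^{q-p\beta}\ge c'R^2 .
\end{equation}
Since $U$ is bounded, \eqref{W} shows that $\ve\le1$ for large $R$. Lemmas
\ref{Lpsi} and \ref{Lup} yield
$$
R^qU(1/R)\le\ve^{-q}U(\ve)\le C+C\ve\int_1^{2/\ve}|f(r)|\,r^{q-p\beta}\,dr .
$$
In the last integral $r\le2/\ve\le2R$ and $q-p\beta-2\ge0$. Therefore
$$
\ve\,r^{q-p\beta}=(\ve r)\,r^{q-p\beta-2}\,r\le C R^{q-p\beta-2}\,r,
$$
and we obtain
$$
R^qU(1/R)\le C+CR^{q-p\beta-2}\int_1^{2R}r|f(r)|\,dr .
$$
By \eqref{W} the left-hand side tends to infinity, so for large $R$ the first
constant can be absorbed. Using \eqref{U} we get
\begin{equation}\label{main}
\int_1^{2R}r|f(r)|\,dr\ge c\,R^{p\beta+2}U(1/R)\ge
c\,R^{\frac{n+3}2}\,v(R^{-1/2}).
\end{equation}
Put $\la=4R^2$ and $E=r^2$. Then \eqref{main} is the first inequality in
\eqref{E1}. The second one follows from \eqref{S}, since
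$|N(E,0)-N(E,k)|\le\gm(E)$.

The Weyl law on the closed manifold $X_*$ has the form
$\cN(r,0)=c_Xr^n+O(r^{n-1})$, see \cite{H68}. By Lemma \ref{Llip},
\begin{equation}\label{ov}
\gm(r^2)\le\cN(r+C_0,0)-\cN(r-C_0,0)\le Cr^{n-1},\qquad r\ge1 .
\end{equation}
Integration gives the last inequality in \eqref{E1}. Finally, \eqref{E2} follows
from \eqref{E1} and \eqref{vk}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
If $\gm(E)>0$, then $E\in\sigma(H)$. The sets $\sigma(H)$ and $\sigma_{ac}(H)$
differ by a discrete set. Using \eqref{ov} and integrating by parts, we obtain
$$
\big|\sigma_{ac}(H)\cap(-\infty,\la]\big|\ge
c\int_1^\la\frac{\gm(E)\,dE}{E^{(n-1)/2}}\ge
c\,\frac{n-1}2\int_1^\la\frac{\gS(E)\,dE}{E^{(n+1)/2}} .
$$
Now \eqref{E1} gives \eqref{E3}. By \eqref{vk}, the integrand in \eqref{E3} is at
least $cE^{(1-n)/2}$, which gives the bounds for $n=2$ and $n=3$. For $n=1$ the
measure is infinite by \eqref{E2}, since $\gm$ is bounded by \eqref{ov}.
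\end{proof}

\section{Estimates of the absolutely continuous spectrum}\label{S5}

\subsection{Smooth coefficients}
We need Beurling's gap theorem \cite[Chapter VII]{Ko88}. Let $\mu$ be a finite
complex measure on $\R$ that has no mass on the intervals $(s_j,t_j)$, where
$0<s_1<t_1<s_2<t_2<\dots$ and $\sum_j((t_j-s_j)/s_j)^2=\infty$. The theorem states
that if $\widehat\mu$ vanishes on an interval, then $\mu=0$.

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{i}) The flat bands cancel in \eqref{f}, so
$f(r)=\widetilde\cN(r,0)-\widetilde\cN(r,k)$. By \eqref{lip},
$$
|f(r)|\le\widetilde\cN(r+C_0,0)-\widetilde\cN(r-C_0,0).
$$
Together with \eqref{lip2}, this gives
$$
\int_1^{2R}r|f(r)|\,dr\le 2R\cdot2C_0\,\widetilde\cN(2R+C_0,0)
\le4C_0R\,N_{ac}\big((2R+2C_0)^2\big).
$$
Now \eqref{E4} follows from \eqref{main} and \eqref{vk}.

\emph{ii}) Consider the even tempered measure
$$
\mu=\sum_j\sum_\pm\Big(\delta_{\pm\sqrt{\la_j(0)}}-\delta_{\pm\sqrt{\la_j(k)}}\Big).
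$$
On the positive half-line it equals $df$, so $\mu\ne0$ by \eqref{main}. If
$r^2\notin\sigma(H)$, then $f(r)=0$. Since $f$ is right-continuous and the flat
bands are discrete, $f$ vanishes on each interval
$\big(\sqrt{E_j^-},\sqrt{E_j^+}\big)$. Hence $\mu$ has no mass there.

Let $h$ be an even function with $\widehat h\in C_0^\infty((-L,L))$. By the finite
speed of propagation, the smooth kernel of $h(\sqrt H)$ vanishes at $(x,x+m)$ for
all $m\in I_k$. Therefore
$$
\int h\,d\mu=2\sum_m\big(1-e^{i\langle m,k\rangle}\big)
\int_\Omega h(\sqrt H)(x,x+m)\,dx=0 .
$$
Thus $\widehat\mu=0$ on $(-L,L)$. Choose a Schwartz function $w$ that is non-zero
at some atom of $\mu$ and satisfies
$\operatorname{supp}\widehat w\subset[-L/2,L/2]$. Then $w\mu$ is a non-zero finite
measure whose Fourier transform vanishes on $(-L/2,L/2)$. Beurling's theorem gives
$\sum_j\big((E_j^+/E_j^-)^{1/2}-1\big)^2<\infty$, which is equivalent to
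\eqref{E5}. There is no unbounded gap by part \emph{i}), and the last statement
follows.
\end{proof}

\subsection{Measurable coefficients and the best constant}
Let $H$ be the operator \eqref{H} or \eqref{Hr}. The kernel $P_t(x,y)$ of $e^{-tH}$
is continuous and strictly positive. For every $\kappa>0$ it satisfies
\begin{equation}\label{gau}
P_t(x,y)\le C_\kappa t^{-n/2}\exp\Big(-\frac{\rho(x,y)^2}{(4+\kappa)t}\Big),
\qquad0<t\le1 .
\end{equation}
For $V=0$ this is proved in \cite{LY86} for manifolds and in
\cite[Chapter 3]{D89} for measurable coefficients. A bounded potential changes the
kernel by a factor between $e^{-t\|V\|_\infty}$ and $e^{t\|V\|_\infty}$.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\theta=\pi\limsup N_{ac}(\la)/\sqrt\la$. We may assume that $\theta<\infty$,
and we must show that $\theta\ge L=L(k)$ for each $k\ne0$. Let $\alpha_j$ and
$\alpha_j'$ be the reduced eigenvalues of $H(0)$ and $H(k)$. The flat bands cancel
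in the difference of the heat traces, so
\begin{equation}\label{Th}
\Theta(t):=\sum_je^{-t\alpha_j}-\sum_je^{-t\alpha_j'}
=\sum_{m\in I_k}\big(1-\cos\langle m,k\rangle\big)\int_\Omega P_t(x,x+m)\,dx>0 .
\end{equation}
For $m\in I_k$ we have $\rho(x,x+m)\ge\max\{L,\,c|m|-C\}$. Hence \eqref{gau} shows
that, for every $0<\ell<L$,
\begin{equation}\label{Th2}
\Theta(t)\le C_\ell\,e^{-\ell^2/(4t)},\qquad t>0 .
\end{equation}
For $t\ge1$ this bound holds simply because $\Theta$ is bounded there.

By \eqref{lip2}, the counting functions of $\sqrt{\alpha_j}$ and of
$\sqrt{\alpha_j'}$ are at most $(\theta/\pi+o(1))r$ as $r\to\infty$. Thus the
products
$$
D_0(z)=\prod_j\Big(1+\frac{z^2}{\alpha_j}\Big),\qquad
D_1(z)=\prod_j\Big(1+\frac{z^2}{\alpha_j'}\Big)
$$
converge. For $y>0$ we have
$$
\log D_0(y)=\int_0^\infty\widetilde\cN(r,0)\,\frac{2y^2\,dr}{r(r^2+y^2)}
\le(\theta+o(1))\,y,
$$
and the same bound holds for $D_1$. Since $|D_i(z)|\le D_i(|z|)$, both are even
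entire functions of exponential type. Moreover,
\begin{equation}\label{der}
\frac d{dy}\log\frac{D_0(y)}{D_1(y)}=2y\int_0^\infty e^{-ty^2}\Theta(t)\,dt,
\qquad y>0 .
\end{equation}
The right-hand side is positive by \eqref{Th}. By \eqref{Th2} and the inequality
$ty^2+\ell^2/(4t)\ge\ell y$, it is $O(e^{-\ell y})$ as $y\to\infty$ for every
$\ell<L$. So $D_0/D_1$ increases strictly to a finite limit $c_0$, and
$$
0<c_0-\frac{D_0(y)}{D_1(y)}\le C_\ell\,e^{-\ell y},\qquad y\ge0 .
$$
The function $F=c_0D_1-D_0$ is therefore even, entire, of exponential type and not
identically zero. On the real line it satisfies
$|F(y)|\le C_\ell\,e^{(\theta-\ell+o(1))|y|}$.

Suppose that $\theta<L$. Then $F$ decays exponentially on $\R$, so its Fourier
transform is analytic in a strip. By the Paley--Wiener theorem this transform also
has compact support. Hence $F=0$, a contradiction.
\end{proof}

\section{Examples}\label{S6}

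\begin{proof}[Proof of Example \ref{Ex}]
Since $n-1\ge2$, there is a matrix $S\in SL(n-1,\Z)$ none of whose eigenvalues is a
root of unity. Let $g_t$, $t\in\R$, be a smooth family of positive quadratic forms
of determinant $1$ on $\R^{n-1}$ such that $g_{t+1}(Sy)=g_t(y)$. Such a family
exists because the set of these forms is connected. Put
$$
X=\R\times(\R^{n-1}/\Z^{n-1}),\qquad\text{with the metric }dt^2+g_t .
$$
The group $\Z$ acts on $X$ by the powers of the isometry $(t,y)\mapsto(t+1,Sy)$. We
have $\rho(x,x+m)\ge|m|$, with equality on the line $y=0$. Since $1\in I_k$ for all
$k\ne0$, it follows that $L(k)=1$.

Write $u=\sum_\eta u_\eta(t)e^{2\pi i\langle\eta,y\rangle}$, $\eta\in\Z^{n-1}$. The
operator $-\Delta$ acts on $u_\eta$ as
$$
h_\eta=-\frac{d^2}{dt^2}+4\pi^2|\eta|_t^2,
$$
where $|\cdot|_t$ is the norm dual to $g_t$. We have $|\eta|_{t+1}=|S^T\eta|_t$. For
$\eta\ne0$ the lattice points $(S^T)^l\eta$, $l\in\Z$, are distinct. Hence
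$|\eta|_t\to\infty$ as $t\to\pm\infty$, and $h_\eta$ has discrete spectrum on
$L^2(\R)$.

The Floquet condition reads $u_\eta(t+1)=e^{ik}u_{S^T\eta}(t)$. So the components
along the orbit of $\eta\ne0$ are determined by the single function $u_\eta$ on
$\R$, and their total norm over $0\le t\le1$ equals $\|u_\eta\|_{L^2(\R)}$. Thus
each non-zero orbit contributes to $H(k)$ one copy of $h_\eta$, which does not
depend on $k$. The component $\eta=0$ contributes the eigenvalues $(2\pi l+k)^2$,
$l\in\Z$. Therefore
$$
\widetilde N(\la,k)=\#\{l\in\Z:\ (2\pi l+k)^2\le\la\}.
$$
For $\la>0$ with $\sqrt\la\notin\pi\Z$, this function of $k$ takes exactly two
consecutive integer values, and its mean is $\sqrt\la/\pi$. Hence $\gm(\la)=1$ for
almost all $\la>0$, and \eqref{E7} follows from \eqref{S} and \eqref{Nac}.
\end{proof}

\end{document}
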